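\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[headings]{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\calH{\mathcal H}
\def\calR{\mathcal R}
\def\calZ{\mathcal Z}
\def\e{\varepsilon}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\def\bp{\mathbf p}
\def\be{\mathbf e}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Divergence of the Kashaev power series of a nontrivial knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kashaev invariants of a knot $K$ have a formal expansion $F_K(x)$ at $q=1$,
which for the trefoil is essentially the Kontsevich-Zagier series. We prove that
$F_K(x)$ diverges for every nontrivial knot. It follows that the Kashaev invariants
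detect the unknot, as the volume conjecture predicts. The main analytic step
shows that suitable Galois conjugates of the Kashaev invariants grow
exponentially as soon as the knot exterior has a hyperbolic piece. An arithmetic
argument in the Habiro ring turns this growth into divergence. Knots of volume
zero are treated by Borel summation.
\end{abstract}

\maketitle
\tableofcontents

\section{The power series of a knot and two problems}

\subsection{Introduction}

Quantum topology attaches to every knot $K\subset S^3$ a formal power series
$$
F_K(x)=\sum_{n=0}^\infty a_{K,n}\,x^{-n}\in\BQ[[1/x]].
$$
Costin and Garoufalidis \cite{CG} conjectured that this series is resurgent, and
computed the singularities of its Borel transform for the trefoil. Their program
rests on the expectation that $F_K(x)$ diverges in general: a convergent series
has no Borel singularities from which geometry could be read. We show that the
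expectation fails for exactly one knot, the unknot.

\subsection{The Kashaev invariant and its expansion}

Write $\be(\tau)=e^{2\pi i\tau}$, $(q)_n=(1-q)\cdots(1-q^n)$ and
$\lambda_n=q^n+q^{-n}$. Let $J_n(q)$ be the $n$-th colored Jones polynomial of $K$,
normalized to be $1$ for the unknot. By \cite{Ha2} there are
$C_k\in\BZ[q^{\pm1}]$ with
\begin{equation}\label{eq.cyc}
J_n(q)=\sum_{k\ge0}C_k(q)\prod_{j=1}^k(\lambda_n-\lambda_j).
\end{equation}
Replacing $\lambda_n$ by $2$ gives an element $f_K$ of the Habiro ring
$\calH=\varprojlim\BZ[q]/((q)_n)$; see \cite{HL}. An element of $\calH$ has a Taylor
series at every root of unity, and is determined by its series at $q=1$
\cite{Ha1}. The Kashaev invariants \cite{Ka,MM} and the series above are
$$
\la K\ra_N=J_N(\be(1/N))=f_K(\be(1/N)),\qquad F_K(x)=f_K(e^{-1/x}).
$$
For the unknot, $f_K=1$.

\begin{problem}\label{prob.1}
For which knots does $F_K(x)$ diverge?
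\end{problem}

\begin{problem}\label{prob.2}
Do the numbers $\la K\ra_N$ detect the unknot?
\end{problem}

\subsection{Earlier work}

Problem \ref{prob.1} is the qualitative part of \cite[Problem 2]{CG}, which asks
for the asymptotics of $a_{K,n}$. Garoufalidis and L\^e proved the upper bound
$|a_{K,n}|\le C^{n+1}n!$ for all knots \cite{GL2}. Lower bounds have come from
explicit formulas, as for the trefoil \cite{Za,CG} and for families of torus knots
\cite{CF}. For the first hyperbolic knots there is a detailed conjectural picture,
supported by computation \cite{GZ,GGMW}.

H.~Murakami and J.~Murakami \cite{MM} showed that their volume conjecture
implies a positive answer to Problem \ref{prob.2}, and hence that finite type
invariants detect the unknot. We know of no earlier unconditional answer to
Problem \ref{prob.2}. A version of the preprint \cite{CC} asserts that $J_2$ detects
the unknot. We do not use this, and it would not settle either problem, since $f_K$
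is not known to determine $J_2$.

\section{Solving the two problems}

\subsection{Statement of the results}

\begin{theorem}\label{thm.1}
For a knot $K\subset S^3$ the following are equivalent.
\begin{itemize}
\item[(a)] $K$ is the unknot.
\item[(b)] $F_K(x)$ converges for large $x$.
\item[(c)] For every $\delta>0$ there is $R$ with $|a_{K,n}|\le R^{n+1}n!^{\delta}$ for all $n$.
\item[(d)] $|\la K\ra_N|=1$ for infinitely many prime powers $N$.
\end{itemize}
\end{theorem}

In particular the colored Jones polynomials detect the unknot, and so do the
finite type invariants $a_{K,n}$.

Let $V(K)$ be the sum of the volumes of the hyperbolic pieces in the JSJ
decomposition of the exterior $E(K)$. When $V(K)>0$, Theorem \ref{thm.1}
is a consequence of the next two results.

\begin{theorem}\label{thm.2}
For every nontrivial knot $K$ there are constants $C,D$ such that, for all large
even $n$,
$$
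\max_{1\le k\le D}\Big|f_K\Big(\be\Big(\frac{n}{kn+1}\Big)\Big)\Big|
\ \ge\ n^{-C}\exp\Big(\frac{V(K)}{2\pi}\,n\Big).
$$
\end{theorem}

For hyperbolic knots this is the exponential rate predicted by the quantum
modularity conjecture \cite{GZ}.

\begin{theorem}\label{thm.3}
For every knot $K$ there is $\delta>0$ with the following property. If
$|a_{K,n}|\le R^{n+1}n!^\delta$ for some $R$ and all $n$, then $P(q,f_K)=0$ in
$\calH$ for some nonzero $P\in\BZ[q,y]$.
\end{theorem}

\subsection{Plan of the proof}

In Section \ref{sec.tri} we triangulate $S^3$ so that $K$ runs through all the
vertices, and we give the tetrahedra nonnegative angles of total volume $V(K)$,
with angle sum zero along $K$. Angles of this kind were introduced by Andersen and
Kashaev \cite{AK}. The construction is related to the inflations of \cite{JR}, and
uses very small cusps as in \cite{GS}.

In Section \ref{sec.sum} we use the state sum of Baseilhac and Benedetti to write
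$|f_K|^2$ at a root of unity as a sum of products of quantum trinomial coefficients.
This is a finite analogue of the Kashaev-Luo-Vartanov integral \cite{KLV}; compare
\cite{Wo}.

In Section \ref{sec.int} we express this sum at $\tau/(c\tau+1)$ as the scalar product
of an analytic vector $A_c(\tau)$ with a vector that does not depend on $c$. The angles
force $A_c(\tau)$ to be exponentially small near $\tau=-1/c$, and a linear relation among
the $A_c$ gives Theorem \ref{thm.2}. The idea that such modular transformations
are governed by state integrals is due to Garoufalidis and Zagier \cite{GZ}, and
residue computations at rational points go back to \cite{GK}.

Section \ref{sec.arith} proves Theorem \ref{thm.3} by Siegel's method of auxiliary
polynomials. Section \ref{sec.zero} treats knots with $V(K)=0$ and completes the proof of
Theorem \ref{thm.1}. The Appendix contains an estimate for the double sine function.

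\subsection{What is not proved}

The roots of unity in Theorem \ref{thm.2} are Galois conjugates of those in the
volume conjecture, and we do not prove that conjecture. Nor do we locate the Borel
singularities of $F_K(x)$, or show that its Gevrey order is exactly one. The method
does not apply to closed 3-manifolds.

\section{A triangulation with angles}\label{sec.tri}

A triangulation is a collection of tetrahedra with faces glued in pairs. An
{\em H-triangulation} of $K$ is a triangulation of $S^3$ in which every edge has
distinct endpoints, and $K$ is a cycle of edges passing through every vertex.
Let $\Lambda(\theta)=-\int_0^\theta\log(2\sin s)\,ds$ be the Lobachevsky function.

\begin{proposition}\label{prop.tri}
Every nontrivial knot $K$ has an H-triangulation with an angle $\alpha\in[0,\pi]$
on each pair of opposite edges of each tetrahedron, such that the three angles of a
tetrahedron add up to $\pi$, the angles around an edge add up to $0$ if the edge lies in
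$K$ and to $2\pi$ otherwise, and $\sum\Lambda(\alpha)=V(K)$.
\end{proposition}

\subsection{Drawings of spines}

We work with the dual objects; see \cite{Mv}. A {\em simple polyhedron} is locally
modelled on the 2-skeleton dual to a tetrahedron. It has vertices, triple lines
and regions. We view a region as a compact surface whose boundary is divided by
{\em corners} into {\em sides}. For now a region need not be a disc, and a side may
be a circle. The six corners at a vertex form three opposite pairs. The polyhedron
is {\em angled} if these pairs carry numbers in $[0,\pi]$ with sum $\pi$. Its volume is
the sum of $\Lambda$ over all pairs. A vertex with an angle $0$ contributes nothing.

Let $X$ be an angled simple spine of a knot exterior $E$. Thus $E$ is the mapping
cylinder of a locally injective map $p:T=\partial E\to X$. The preimages of the regions
tile $T$, and each region is covered twice, once from either side. An
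{\em $\e$-drawing} of $X$ consists of the following.
\begin{itemize}
\item[(D1)] A flat metric with polygonal boundary on each region, and a parallel unit
vector field along each side, its {\em nominal direction}. The side deviates from this
direction by less than $\e$. At a corner the nominal direction turns by the assigned
angle, and the true exterior angle is within $2\e$ of it.
\item[(D2)] A parallel unit vector field on each tile, called {\em horizontal}. Two
adjacent tiles agree on the oriented angle from the horizontal to the nominal direction
of their common side.
\end{itemize}
The gluings along triple lines are piecewise linear, but need not be isometric.
By (D2), directions on $T$ are elements of $\BR/2\pi\BZ$. The {\em data} of the drawing
are the nominal directions of all sides, together with the direction in each tile of the
horizontal field of the opposite tile. The Gauss-Bonnet formula and (D1) give
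\begin{equation}\label{eq.GB}
\text{the angles at the corners of a region $R$ add up to }2\pi\chi(R).
\end{equation}

\subsection{Attaching walls}\label{sub.attach}

Let $Y$ be an angled simple polyhedron outside $E$ which meets $T$ transversally
in a trivalent graph $\Gamma$, possibly a circle. Suppose that the edges of $\Gamma$ have
nominal directions, and that its vertices carry three angles in $[0,\pi]$ with sum $\pi$,
so that (D1) holds along $\Gamma$ for the components of $T\setminus\Gamma$. Make $\Gamma$
polygonal and generic by a small perturbation. Let $X'$ be the union of $X$, $Y$ and the
mapping cylinder of $p|_\Gamma$. This is a simple polyhedron.

Besides the vertices of $X$ and $Y$, it has one vertex for each vertex of $\Gamma$,
to which we give the angles just mentioned. It also has a vertex wherever $p(\Gamma)$
crosses a triple line of $X$ or crosses itself. At such a crossing two curves meet in
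a sheet, and a wall is attached along each, on opposite sides of the sheet. We give the
corners of the two walls the angle $0$. We give the four corners in the sheet the exterior
angles $\beta,\pi-\beta,\beta,\pi-\beta$ determined by the nominal directions.

Suppose that the data and the nominal directions of $\Gamma$ lie in a fixed finite set
$\Theta$. Then $\beta\in[0,\pi]$ as soon as $\e$ is less than some $\e_\Theta>0$. Indeed,
nominally parallel curves give $\beta\in\{0,\pi\}$, and all other curves cross in the
same sense as their nominal directions. Thus $X'$ is angled. The crossings
change neither the volume nor the angle sums of the regions of $Y$. The pieces into
which the regions of $X$ are cut still satisfy (D1).

\subsection{Spines of knot exteriors}

\begin{lemma}\label{lem.spine}
For a nontrivial knot $K$ there are a flat structure $T_0=\BC/L$ on $\partial E(K)$, a
finite set $P\subset T_0$ and a finite set $\Theta$ with the following property. For every
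$\e>0$ there are an angled simple spine of $E(K)$ of volume $V(K)$, an $\e$-drawing of it with
data in $\Theta$, and a piecewise linear homeomorphism $g:T\to T_0$ isotopic to the identity,
whose differential, in the horizontal frames, is within $\e$ of the identity matrix
outside the preimage of the $\e$-neighborhood of $P$.
\end{lemma}

\begin{proof}
We use induction on the number of JSJ pieces. Either $K$ is composite, a cable or a torus
knot, or the piece containing $\partial E(K)$ is hyperbolic and its complement is a union
of exteriors of nontrivial knots; see \cite{Bu}.

{\em Composite knots.} Let $K=K_1\#K_2$. Scale both flat tori so that the meridians have
length $1$. Choose in each a straight meridian missing $P$, and pull it back by $g$. Join
the two spines by a flat annulus attached along these curves, as in Section \ref{sub.attach}.
The result is a spine of $E(K)$. The new $T_0$ is obtained by cutting the old tori
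along the meridians and joining them by two copies of the annulus. After a
rotation, the horizontal fields and the maps $g$ extend over these copies.

{\em Cables and torus knots.} The exterior of a cable is the union of the exterior of its
companion and a solid torus, along an annulus which winds $d\ge2$ times around the
solid torus. Attach a flat annulus along a straight curve of the cabling slope missing $P$,
and wrap its other end $d$ times around the core of the solid torus. For a torus knot, wrap
both ends of one annulus around cores in this way.

If $d\le3$ the result is simple. Otherwise replace the $d$-pod in the cross section of the
core by a small trivalent planar tree. After one turn around the core the tree comes back
rotated. We restore it by Whitehead moves, all placed near one point of the core.
Each move creates a vertex. We give the angle $\pi$ to the two regions that end
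there, and $0$ to the others. The new regions are drawn as very thin strips with pointed ends,
with all sides nominally parallel to the core. Again $T_0$ receives two copies of the annulus,
and we add to $P$ the points lying over the chosen point. The map $g$ compresses these
copies slightly to make room for the strips.

{\em A hyperbolic outer piece.} Write $E(K)=H\cup E(K_1)\cup\dots\cup E(K_k)$ with $k\ge0$.
Call the cusp of $H$ at $K$ outer and the others inner. Take the Epstein-Penner
decomposition \cite{EP} for a fixed outer horoball and sufficiently small inner ones. It is
dual to the cut locus of the horoballs. Put an inner cusp at $\infty$, with lattice $L'$.
When its horoball is high enough, its only neighbors are the outer horoballs of largest
Euclidean diameter. Their centers form an $L'$-periodic set $S\subset\BC$, and the cells at
$\infty$ are the cones over the Delaunay polygons of $S$.

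The shape of this cusp need not agree with that of the flat torus of the adjacent $K_i$.
We first correct for this. Write the linear map which induces the gluing as $OQ$, with $O$
orthogonal and $Q$ symmetric and positive. Let $\Delta$ be a periodic triangulation refining
the Delaunay subdivision of $S$ for the form $\la Qz,z\ra$. Finitely many flips of
non-Delaunay edges lead from $\Delta$ to an ordinary Delaunay triangulation \cite{BS}. At each
flip, the cone over the two new triangles is the union of the cone over the two old ones and
the ideal tetrahedron spanned by their four vertices. So we may replace the cells at $\infty$ by
the cone over $\Delta$, together with one ideal tetrahedron for each flip.

Triangulate each of the remaining cells by coning from a vertex. Where the two
triangulations of a face differ, insert tetrahedra with angles $(\pi,0,0)$ to change one into
the other. We obtain an ideal triangulation of $H$, with angle sums $2\pi$ and volume
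$\mathrm{vol}(H)$. No tetrahedron has two inner vertices. Hence the dual spine consists of an
embedded torus around each inner cusp, and a polyhedron $Y$ which meets that torus in the graph
$\Gamma$ dual to $\Delta$.

For $a\in S$ consider the set of $y\in\BC$ at which $\la y,a\ra-\frac12\la Qa,a\ra$ is largest
among the points of $S$. These sets form a $QL'$-periodic tiling whose edges are perpendicular to
the dual edges of $\Delta$. Applying $O$, we get a straight realization of $\Gamma$ on the flat
torus of $K_i$, whose exterior angles are the dihedral angles of the cone over $\Delta$.
Edges dual to the added diagonals of $\Delta$ have length zero. We give them a tiny length in
their nominal direction, which bends the others arbitrarily little. Translate $\Gamma$ off the
exceptional set of $K_i$, pull it back by the map $g$ of $K_i$, and attach $Y$ along it to the spine
of $E(K_i)$. Doing so for all $i$ gives an angled simple spine of $E(K)$ of volume $V(K)$.

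It remains to draw it. Let $T_0$ be the outer cusp torus, tiled by the vertical projections of the
faces of its Ford domain, and let $P$ be the set of vertices of this tiling. Paired faces have isometric
projections, since the reflection in a face exchanges its two horoballs. The exterior angles of
these polygons are the dihedral angles of the dual cells. Each region of $Y$ is a disc with angle
sum $2\pi$. It has a limit shape, in which some sides have length zero: a Ford polygon,
an edge of one, or a point. We draw it as a convex polygon very close to this shape, with sides
within $\e$ of their nominal directions. The regions that come from the $K_i$ keep their
drawings.

The latter regions and all short sides lie in discs of $T$, which we let $g$ send into the
$\e$-neighborhood of $P$. Elsewhere $T$ consists of the Ford polygons and thin strips along their
edges, so $g$ can be taken to be nearly isometric. The horizontal field of $T_0$ extends over
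the discs, because the nominal interior angles at each vertex of $T$ add up to $2\pi$.
On each component of the complement of $\Gamma$ it differs from the horizontal field of $K_i$ by a
rotation independent of $\e$. So the data lie in a fixed finite set.
\end{proof}

\subsection{Proof of Proposition \ref{prop.tri}}

Apply Lemma \ref{lem.spine}, rotate so that the meridian of $T_0$ is horizontal, and add $0$ to
$\Theta$. We claim that, for small $\e$, there are piecewise smooth bi-Lipschitz coordinates
$(\theta,h)\in(\BR/\BZ)^2$ on $T$ in which the circles $h=\mathrm{const}$ are meridians deviating
from the horizontal by less than $\e_\Theta/2$.

Fix $0<\varphi<\e_\Theta/10$ with $\varphi\notin\Theta$ modulo $\pi$. For small $\e$ the lines of
direction $\varphi$ in the tiles are transverse to all sides. At a vertex of $T$ exactly one tile
contains the direction $\varphi$, and exactly one contains $\varphi+\pi$. So these lines form a
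nonsingular oriented foliation. By the Poincar\'e-Bendixson theorem, the $\e$-neighborhood of each
point of $P$ lies in a flow box of its image in $T_0$, of diameter $O(\e)$. We use this foliation
in the flow boxes, and horizontal circles at a fixed distance from $P$. A leaf is displaced by $O(\e)$
in crossing a box, and can be brought back to its height with slope $O(\e)$. This proves the claim.
Fix such a spine $X$.

Extend the coordinates over the solid torus $S^3\setminus\mathrm{int}\,E(K)$ by a radial coordinate
$\rho\in[0,\infty]$, with $\rho=0$ on $T$ and $\rho=\infty$ on $K$. Cover the $\theta$-circle by
short open arcs $J_1,\dots,J_s$. Choose generic piecewise linear functions $\rho_i(\theta)$,
negative exactly on $J_i$, and read their indices modulo $s$. Let $v$ be a large multiple of $s$.
Take $v$ meridian discs, each a graph of $h$ over $(\theta,\rho)$, the first being $h=0$.
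Let the $i$-th gap between consecutive discs be proportional to
$$
\min\big(1,\max(0,\rho-\rho_i(\theta))\big),
$$
normalized so that $s$ consecutive gaps add up to $s/v$. The union $Y$ of the discs is a simple
polyhedron, which cuts the solid torus into $v$ chambers. The $i$-th chamber meets $T$ in a bigon
over $J_i$. Chambers $i<j$ are adjacent along
$$
\max(0,\rho_i,\rho_j)<\rho<\min_{i<k<j}\rho_k ,
$$
which is empty unless $j-i\le s$. For $j=i+1$ this region is a disc pierced once by $K$. For $j>i+1$
each of its components is a disc between two graphs, with two tips.

Give the angle $\pi$ to all these tips and to the tips of the bigons on $T$, and $0$ to all other
corners. At each vertex exactly one opposite pair receives $\pi$. Indeed, where $\rho_j$ crosses
$\rho_k$ between chambers $i<j<k<l$, the tips belong to the regions $(i,k)$ and $(j,l)$. Where
$\rho_j$ crosses $0$ between $i<j<k$, they belong to $(i,k)$ and to the $j$-th bigon.

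The edges of $\Gamma=Y\cap T$ have slope $O(1/v)$ in the coordinates $(\theta,h)$. For large $v$ we
may therefore declare them nominally horizontal and attach $Y$ to $X$. The resulting angled
polyhedron $X'$ has volume $V(K)$, and its complement consists of $v$ balls. The discs pierced by $K$
have angle sum $0$, and the other regions of $Y$ have angle sum $2\pi$.

A region of $X'$ contained in $X$ has $\chi\ge0$ by \eqref{eq.GB}. If $\chi=0$, all its angles vanish.
A boundary curve then gives a simple closed curve of turning number zero inside a bigon of $T$,
which is impossible. So this region is a disc with angle sum $2\pi$.

All regions of $X'$ are thus discs with corners, and $X'$ is dual to a triangulation of $S^3$. The knot
crosses each ball in an unknotted arc, so it is a cycle of edges through all vertices. Finally, as $p$
is locally injective, distinct points with the same image in $X$ are a definite distance apart. If the arcs
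$J_i$ are short and $v$ is large, such points lie in different bigons. Every region then separates two
different balls, that is, every edge has distinct endpoints. \qed

\section{A formula for $|f_K|^2$}\label{sec.sum}

\subsection{Notation}

Fix the triangulation of Proposition \ref{prop.tri}, and let $r$ be its number of tetrahedra.
Order the vertices, and attach to them distinct rational numbers. A tetrahedron $t$ with vertices
$0<1<2<3$ has a sign $\e_t=\pm1$, which compares this order with the orientation. We number its pairs of
opposite edges $\{01,23\},\{12,03\},\{02,13\}$ by $i=0,1,2\in\BZ/3$, and write $\nu=(t,i)$.
If $z_0,\dots,z_3$ are the numbers at its vertices, put
$$
w_0=\frac{(z_2-z_1)(z_3-z_0)}{(z_2-z_0)(z_3-z_1)},\qquad
(\sigma_0,\sigma_1,\sigma_2)=(1-w_0,\,w_0,\,-1),\qquad w_i=-\frac{\sigma_{i+1}}{\sigma_{i+2}} .
$$
The product of the cross-ratios $w_\nu^{\e_t}$ around each edge is $1$.

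For a function $m$ on the edges, let $M_{t,i}$ be its sum over the $i$-th pair of $t$, and put
$\ell_{t,i}(m)=\e_t(M_{t,i+2}-M_{t,i+1})$. For integral $m$ the edge relations give
\begin{equation}\label{eq.chi}
\prod_\nu\sigma_\nu^{\ell_\nu(m)}=(-1)^{\sum_e\deg(e)m_e}=:\chi(m).
\end{equation}

\begin{lemma}\label{lem.ell}
There are $r$ edges, which we number $1,\dots,r$, such that over $\BR$, and over $\BZ/N$ for odd $N$,
each value of $\ell$ is attained at a unique $m$ supported on these edges. Over $\BR$, the image of
$\ell$ consists of all families with sum zero in each tetrahedron and around each edge.
\end{lemma}

\begin{proof}
If $\ell(m)=0$, then $\mu_a=(m_{ab}+m_{ac}-m_{bc})/2$ is the same for all triangles $abc$ at a vertex
$a$. So the kernel of $\ell$ consists of the functions $m_{ab}=\mu_a+\mu_b$. Such a function can be
prescribed, uniquely, on the edges of one triangle and of a forest joining the other vertices to it. By
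Euler's formula $r$ edges remain.

The sum of $\ell(m)$ around an edge telescopes to zero. Consider the map which takes edge sums, on the
$2r$-dimensional space of families with sum zero in each tetrahedron. Its transpose has the same kernel as
$\ell$. So it has rank $r$, and its kernel is the image of $\ell$.
\end{proof}

\subsection{The state sum of Baseilhac and Benedetti}

We recall \cite{BB1}, \cite[Sec.2]{BB2} and \cite[Thm.1.1]{BB3}. There are integers $\mathsf f_\nu$ and
$\mathsf c_\nu$, the flattenings and charges, as follows. The numbers
$\mathsf l_\nu=\log w_\nu+\pi i\mathsf f_\nu$ add up to $0$ in each tetrahedron, and the
$\e_t\mathsf l_\nu$ add up to $0$ around each edge. The $\mathsf c_\nu$ add up to $1$ in each
tetrahedron, to $0$ around the edges of $K$, and to $2$ around the other edges. The integers
$$
\kappa_\nu=\mathsf c_\nu-\e_t\,\mathrm{Im}(\mathsf l_\nu)/\pi
$$
have the same sums as the $\mathsf c_\nu$, and hence as the $\alpha_\nu/\pi$.

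Let $N>1$ be odd and $\zeta=\be(1/N)$. Halves are taken in $\BZ/N$, and $N$-th roots of real numbers are real.
Put
$$
w'_\nu=\exp\frac{\log w_\nu+(\mathsf f_\nu-\e_t\mathsf c_\nu)(N+1)\pi i}{N}
=w_\nu^{1/N}\zeta^{-\e_t\kappa_\nu/2},
$$
$$
\omega(u,v|n)=\prod_{j=1}^n\frac{v}{1-u\zeta^j},\qquad
[u]=\frac{1-u^N}{N(1-u)},\qquad
h(u)=\prod_{j=1}^{N-1}\frac{(1-u\zeta^{-j})^{j/N}}{(1-\zeta^{-j})^{j/N}} ,
$$
with principal powers in $h$. In each tetrahedron take $u=w'_0$ and $v=1/w'_1$, and set
$$
\psi_+(n)=h(u)\,\omega(u,v|n),\qquad \psi_-(n)=\frac{[u]}{h(u)\,\omega(u/\zeta,v|n)} .
$$
A state $x$ labels the faces by $\BZ/N$, and $x_a$ denotes the label opposite to the vertex $a$ of $t$.
The theorem we need is
\begin{equation}\label{eq.BB}
|\la K\ra_N|=N^{2-\#\mathrm{vertices}}\Big|\sum_x\prod_t
\big((w_0')^{-\mathsf c_1}(w_1')^{\mathsf c_0}\big)^{\frac{N-1}2}
\delta_{x_0+x_2,x_1}\,\zeta^{\e_t(x_0x_3+x_3^2/2)}\,\psi_{\e_t}(x_2-x_3)\Big| .
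\end{equation}

\subsection{A sum of trinomial coefficients}

Let $\BQ_0$ be the set of reduced fractions $\tau=M/N$ with $M$ even and $N>0$ odd. Then
$\xi=e^{\pi i\tau}$ is a primitive $N$-th root of unity. Put $\{n\}=\xi^n-\xi^{-n}$ and
$\{n\}!=\{1\}\cdots\{n\}$. For $m\in\BZ^r$ let
$$
k_\nu=\kappa_\nu+\ell_\nu(m),\qquad n_\nu=N\lceil k_\nu/N\rceil-k_\nu\in[0,N-1].
$$
In each tetrahedron the three $n_\nu$ add up to $N-1$ or $2N-1$. Call $m$ {\em admissible} if the sum is always $N-1$,
and define
\begin{equation}\label{eq.Z}
\calZ(\tau)=\sum_{m\in(\BZ/N)^r\ \mathrm{admissible}}\chi(m)\prod_\nu
\frac{\sigma_\nu^{\lceil k_\nu/N\rceil}}{\{n_\nu\}!}.
\end{equation}
The summand is $N$-periodic by \eqref{eq.chi}. For $N=1$ we have $\calZ=\prod\sigma_\nu^{\kappa_\nu}\ne0$.

\begin{proposition}\label{prop.Z}
For $\tau=M/N\in\BQ_0$ with $N>1$ we have $|f_K(\be(\tau))|^2=C_N|\calZ(\tau)|$, where
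$\log C_N=O(\log N)$.
\end{proposition}

\begin{proof}
First let $\xi=\zeta^{1/2}$. Put $u_0=\sigma_1^{1/N}$, $v_0=\sigma_0^{1/N}$ and
$\omega(n)=\omega(u_0,v_0|n)$, a function on $\BZ/N$. The definitions give
$|h(u_0)|^2=[u_0]$, $|h(u_0\zeta^a)|=|h(u_0)\omega(a)|$ and
$\overline{\omega(-n)}=\omega(-1)/\omega(n-1)$. So, up to constants of modulus one,
$$
\psi_+(n)=[u_0]^{1/2}\zeta^{\kappa_1n/2}\,\omega(n-\kappa_0/2),\qquad
\psi_-(n)=\frac{[u_0]^{1/2}\,\omega(-1)\,\zeta^{\kappa_1n/2}}{\omega(n+\kappa_0/2-1)}=\overline{\psi_+(-n)} .
$$
When $x_1=x_0+x_2$ we have $x_0x_3+x_3^2/2=x_0(x_3-x_2)-\frac12\sum_a(-1)^ax_a^2$. The last sum cancels
in \eqref{eq.BB}, because a face has opposite signs $\e_t(-1)^a$ in its two tetrahedra.

Multiply the sum over $x$ by its complex conjugate, in which we call the state $-y$. Put $d=x-y$ and
$s=(x+y)/2$. Let $s$ take independent values on the two sides of each face, and restore their equality by a
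Fourier sum over a new face variable $p$. With $n=s_2-s_3$, a tetrahedron then contributes
$\psi_{\e_t}(n+\frac{d_2-d_3}2)\,\psi_{-\e_t}(n-\frac{d_2-d_3}2)$ times $\zeta^{\e_t}$ to the power
$$
s_0(d_3-d_2)+d_0(s_3-s_2)+\sum_a(-1)^ap_as_a
=s_0(d_3-d_2+p_0-p_1)+s_2(p_2-p_1-p_3)+n(p_3-d_0).
$$
Summing over $s_0$ and $s_2$ leaves the constraints
$$
d_1=d_0+d_2,\qquad p_2=p_1+p_3,\qquad d_2-d_3=p_0-p_1 .
$$
They say that there are labels $m$ on the six edges, unique up to a constant, such that
$d=m_{ac}-m_{bc}$ and $p=m_{ab}-m_{ac}$ on each face $a<b<c$. The labels of adjacent tetrahedra
differ by constants. These constants form a cocycle on the dual cell complex, and $H^1(S^3;\BZ/N)=0$.
So the labels can be chosen globally.

Now $d_2-d_3=M_1-M_2$ and $p_3-d_0=M_0-M_2$. Up to a fixed power of $N$ and the first factor in
\eqref{eq.BB}, it follows that $|\la K\ra_N|^2=\sum_m\prod_tW_t$, where
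$$
W_t=\frac{v_0^{N-1}}{N}\sum_{n\in\BZ/N}\zeta^{nk_1}\frac{\omega(n-k_0/2)}{\omega(n+k_0/2-1)} .
$$
By the $q$-binomial theorem, the last quotient has the expansion in $u_0$
$$
\frac{v_0^{n_0+1}}{\prod_{j=0}^{n_0}(1-u_0\zeta^n\xi^{2j-n_0})}
=v_0^{n_0+1}\sum_{a\ge0}\frac{\{a+1\}\cdots\{a+n_0\}}{\{n_0\}!}\,u_0^a\zeta^{na}.
$$
The coefficients are $N$-periodic in $a$, and the sum over $n$ selects $a\equiv n_1$. As
$1-u_0^N=v_0^N$, we find
$W_t=v_0^{n_0}u_0^{n_1}\{n_1+1\}\cdots\{n_1+n_0\}/\{n_0\}!$. This vanishes unless $n_0+n_1+n_2=N-1$.
In that case $\{N-1\}!=N$ and $\{N-a\}=-\{a\}$ give
$$
W_t=N\prod_{i=0}^2\frac{\sigma_i^{n_i/N}}{\{n_i\}!}.
$$
By \eqref{eq.chi} and Lemma \ref{lem.ell}, $|\la K\ra_N|^2=\pm C_N\calZ$, where $C_N^N\in\BQ$ and
$\log C_N=O(\log N)$. Raising this to the $N$-th power and applying the Galois group of $\BQ(\zeta)$
gives the result for all $\xi$.
\end{proof}

\section{Integrals and exponential growth}\label{sec.int}

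\subsection{Proof of Theorem \ref{thm.2}}

For an integer $c\ge1$ and a real $\tau>-1/c$ write
$$
j=c\tau+1,\qquad \eta=j/c=\tau+1/c,\qquad \tilde\tau=\tau/j .
$$
If $\tau=M/N\in\BQ_0$, then $\tilde\tau=M/\tilde N\in\BQ_0$, where $\tilde N=cM+N$.

\begin{proposition}\label{prop.A}
There are $D\ge1$, $0<j_0<1$, a function $U:\BQ_0\to\BC^D$, and for every $c\ge1$ a real-analytic function
$A_c:I_c=\{\tau:0<j<j_0\}\to\BC^D$, such that:
\begin{itemize}
\item[(a)] $j^{3r/2}\calZ(\tilde\tau)=A_c(\tau)\cdot U(\tau)$ for all $\tau\in I_c\cap\BQ_0$;
\item[(b)] $|A_c(\tau)|\le\eta^{-C}\exp\big(-V(K)/(\pi c^2\eta)\big)$, where $C$ may depend on $c$.
\end{itemize}
\end{proposition}

The point is that $U$ does not depend on $c$. We need no other information about it.

\begin{proof}[Proof of Theorem \ref{thm.2}]
Take $c_0>D/j_0$. Then $-1/c\in I_{c'}$ whenever $c_0\le c'<c\le c_0+D$. Let $c\le c_0+D$ be minimal such that
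$A_{c_0},\dots,A_c$ are linearly dependent at every point of $I_{c_0}\cap\dots\cap I_c$.
Some maximal minor of $A_{c_0},\dots,A_{c-1}$ is then analytic at $-1/c$ and not identically zero, so it
vanishes there to finite order. By Cramer's rule and (b), for small $\eta=\tau+1/c>0$,
$$
A_c(\tau)=\sum_{k=1}^{c-c_0}\gamma_k(\tau)A_{c-k}(\tau),\qquad
|\gamma_k(\tau)|\le\eta^{-C}\exp\Big(-\frac{V(K)}{\pi c^2\eta}\Big).
$$
Take $\tau=-n/(cn+1)$ with $n$ even, so that $1/\eta=c(cn+1)$, and multiply by $U(\tau)$.
For the index $c$ we have $\tilde\tau=-n$, where $\calZ$ is a nonzero constant. (In particular $c>c_0$.)
For the index $c-k$ we have $\tilde\tau=-n/(kn+1)$. Therefore
$$
1\le n^{C'}e^{-nV(K)/\pi}\max_{1\le k\le D}\Big|\calZ\Big(\frac{-n}{kn+1}\Big)\Big| .
$$
Proposition \ref{prop.Z} and complex conjugation finish the proof.
\end{proof}

The rest of this section proves Proposition \ref{prop.A}.

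\subsection{The integrand}

Let $S(z)$ be the double sine function with periods $j$ and $1$, normalized as in the Appendix. For
$g=(Z,m)\in\BC\times\BZ$ put $z=Z+m/c$ and $\tilde Z=(Z-m\tau)/j$, and let
$$
\ba=(\tau,1),\qquad\bb=(0,1),\qquad\bp=(-2,2c).
$$
These three vectors change $(Z,\tilde Z,z)$ by $(\tau,0,\eta)$, $(0,-\tilde\tau,1/c)$ and $(-2,-2,0)$
respectively. Define
$$
G(g)=(-1)^{e(m)}\prod_{s=0}^{c-1}S\Big(Z+s\tau+\Big\lceil\frac{m+s}c\Big\rceil\Big),
\qquad e(0)=0,\quad e(m+1)-e(m)=\lceil m/c\rceil .
$$
This is a form of the level $c$ quantum dilogarithm of \cite{Di}. The arguments of the factors are $z+s\eta+s'/c$, where
$s$ and $s'$ both run through $0,\dots,c-1$. So $G$ is holomorphic for $\mathrm{Re}\,z>0$.
A shift by $\ba$ or $\bb$ changes only one of these arguments, by $j$ or by $1$. Hence \eqref{eq.S} gives
\begin{equation}\label{eq.G}
G(g+\ba)=2\sin(\pi Z)\,G(g),\qquad G(g+\bb)=2\sin(\pi\tilde Z)\,G(g),\qquad G(g+\bp)=(-1)^cG(g).
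\end{equation}
Also $\prod_{s=1}^{c-1}S(1+s\tau)=1$ by the reflection formula, so
\begin{equation}\label{eq.G0}
G(Z,0)\sim\frac{\sqrt j}{2\pi Z}\qquad(Z\to0).
\end{equation}

Let $B$ be a large constant, to be fixed below, and put $j_0=1/(3B)$ and
$\beta_\nu=\lfloor B(1-3\alpha_\nu/\pi)\rfloor$. For $g\in(\BC\times\BZ)^r$ and small complex parameters
$\delta_\nu$ define
$$
\Psi(g)=\chi(m)\prod_\nu G\big(\beta_\nu\ba+\kappa_\nu\bb+\ell_\nu(g)+(\delta_\nu,0)\big).
$$
Since $\sum_\nu\ell_\nu=0$, the function $\Psi$ is $\bp$-periodic in each variable. So it is a function of
$(z_e,m_e)\in\BC\times\BZ/2c$ for $e=1,\dots,r$.

Put $\xi=e^{\pi i\tau}$, $X_e=e^{\pi iZ_e}$ and $y_\nu=e^{\pi i(\beta_\nu\tau+\delta_\nu)}$. By \eqref{eq.G}, a shift of
$g_e$ by $\ba$ multiplies $\Psi$ by a rational function $\mu_e(X)$. Up to sign it is a product of integer powers of the sines
\begin{equation}\label{eq.sines}
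\big(y_\nu\xi^nX^{\ell_\nu}-y_\nu^{-1}\xi^{-n}X^{-\ell_\nu}\big)/i,\qquad n\in\BZ .
\end{equation}
As an expression in $\xi,y,X$ it depends on neither $c$ nor $B$.

\subsection{A division lemma}

Treat $\xi,y_\nu,X_e$ and new variables $Y_e$ as indeterminates. Let $\calR$ be their ring of Laurent polynomials over
$\BC$, localized at the sines \eqref{eq.sines} in $X$ and in $Y$. Put $u_e=X_e/Y_e-1$. Let $D_e$ be the operator on $\calR$ which
multiplies $X_e$ and $Y_e$ by $\xi$, and then multiplies the result by $\mu_e(X)/\mu_e(Y)$.

\begin{lemma}\label{lem.div}
There are $b_0=1,b_1,\dots,b_r$ and $b_{s,e}$ in $\calR$ such that, for $1\le s\le r$,
\begin{equation}\label{eq.div}
(D_s-1)b_{s-1}=u_sb_s+\sum_{e<s}(D_e-1)b_{s,e}+\sum_{e>s}u_eb_{s,e}.
\end{equation}
\end{lemma}

\begin{proof}
The $2r$ operators $D_e-1$ and $u_e$ commute. On $\calR\otimes\bigwedge\BC^r\otimes\bigwedge\BC^r$ let $d$ be exterior
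multiplication by $(D_e-1)_e$ in the first exterior factor, and let $\partial$ be contraction with $(u_e)_e$ in the second.
These are commuting differentials. The $u_e$ form a regular sequence, so $\partial$ is exact in positive degrees. Moreover
$d1$ lies in the image of $\partial$, because it vanishes for $X=Y$. Starting with $B_0=1$, we can therefore solve
$dB_{s-1}=\partial B_s$ successively, with $B_s$ of bidegree $(s,s)$. Let $b_s$ be the coefficient of $B_s$ at
$(\{1,\dots,s\},\{1,\dots,s\})$, with a suitable sign. The coefficient of the equation at
$(\{1,\dots,s\},\{1,\dots,s-1\})$ is \eqref{eq.div}.
\end{proof}

Write $b_r=\sum_aP_a(X)P'_a(Y)$, a finite sum in which the factors also depend on $\xi$ and $y$.

\subsection{Convergence and decay}

By Lemma \ref{lem.ell} there is $m^0\in\BR^r$ with $\kappa_\nu+\ell_\nu(m^0)=\alpha_\nu/\pi$. Let $\tau\in I_c$ and
$|\delta_\nu|\le\eta$, and consider the tube
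\begin{equation}\label{eq.tube}
0\le\mathrm{Re}\,z_e-m^0_e/c\le2\eta,\qquad e=1,\dots,r .
\end{equation}
There the $z$-coordinate of the $\nu$-th argument of $G$ has real part $\alpha_\nu/(\pi c)+\beta'_\nu\eta$, with
$|\beta'_\nu-B(1-3\alpha_\nu/\pi)|\le8$. Since $3Bj<1$, this real part lies between $(B-8)\eta$ and $1/c-(2B-8)\eta$.
Lemma \ref{lem.bound} of the Appendix gives
\begin{equation}\label{eq.decay}
|\Psi(g)|\le\eta^{-C}\exp\Big(-\frac{V(K)}{\pi c^2\eta}-\pi\Big(\frac B2-8\Big)\sum_\nu|\ell_\nu(\mathrm{Im}\,z)|\Big).
\end{equation}

The sine \eqref{eq.sines} vanishes only where that $z$-coordinate lies in $-n\eta+\BZ/c$. The elements of Lemma
\ref{lem.div} are finite in number and independent of $B$. So for large $B$ their $X$-dependent factors are holomorphic in the tube, and bounded by
$\eta^{-C}\exp(C_1\sum|\mathrm{Im}\,z_e|)$, with $C_1$ independent of $B$ and $c$. As $\ell$ is injective, we can fix $B$,
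independently of $c$, so that \eqref{eq.decay} beats this growth. Then the integrals
$$
A_{c,a}(\tau,\delta)=\sum_{m\in(\BZ/2c)^r}\int_{\mathrm{Re}\,z=m^0/c}\Psi(g)\,P_a(X)\,dz
$$
converge absolutely and satisfy the bound in (b). By Cauchy's estimate, so do their derivatives of any fixed order in $\delta$ at $\delta=0$.

They are also analytic in $(\tau,\delta)$. To see this, write the contour as $z=m^0/c+i\sqrt j\,w$ with $w\in\BR^r$, and let
$\tau$ be slightly complex. The contour meets no singularity. In the asymptotics \eqref{eq.Sasy} the terms quadratic in $w$
remain purely imaginary, and the linear terms vary continuously. So the integrals converge uniformly near each point $(\tau,0)$ with $\tau\in I_c$.

\subsection{Residues}

Now let $\tau=M/N\in I_c\cap\BQ_0$. For a small parameter $\vartheta\ne0$ define $\delta_\nu$ near $0$ by
$$
\sin(\pi N\delta_\nu)=\vartheta\sigma_\nu .
$$
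This choice is independent of $c$. The function $\Psi$ is finite and nonzero at the points $k\ba+l\bb$ with $k,l\in\BZ^r$,
and $\Psi(k\ba+l\bb)\Psi(0)=\Psi(k\ba)\Psi(l\bb)$ by \eqref{eq.G}. Since $\tilde N/j=N$, we have
\begin{equation}\label{eq.period}
\prod_{s=0}^{N-1}2\sin\pi(\delta_\nu+s\tau)=2i^{1-N}\vartheta\sigma_\nu,\qquad
\prod_{s=0}^{\tilde N-1}2\sin\pi(\delta_\nu/j-s\tilde\tau)=2i^{1-\tilde N}\vartheta\sigma_\nu .
\end{equation}
Together with \eqref{eq.chi}, this shows that $\Psi(k\ba)$ has period $N$ in each $k_e$, and $\Psi(l\bb)$ has period
$\tilde N$ in each $l_e$.

To $b\in\calR$ associate the function
$$
b(X,\xi^k)\,\Psi(g)\,\frac{\Psi(0)}{\Psi(k\ba)}\qquad\text{of }\ (g,k)\in(\BC\times\BZ/2c)^r\times(\BZ/N)^r .
$$
On these functions $D_e$ acts as the shift of $(g_e,k_e)$ by $(\ba,1)$. Choose in each variable a strip of width $\eta$
inside \eqref{eq.tube}, with no zero of $u_e$ on its boundary. Define $\Phi_s(b)$ as follows. In the variables $e\le s$, sum over
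$k_e$ and $m_e$, and integrate upwards along the left edge of the strip. In the variables $e>s$, sum over all zeros
$(g_e,k_e)$ of $u_e$ in the strip.

Divide \eqref{eq.div} by $u_s$ and apply $\Phi_s$. The terms with $e>s$ vanish trivially. Those with $e<s$ vanish by Cauchy's
theorem. On the left we get an integral around the $s$-th strip, and $1/u_s$ has residue $1/(\pi i)$ at each of its poles. Hence
$\Phi_s(b_s)=2\Phi_{s-1}(b_{s-1})$, and $\Phi_r(b_r)=2^r\Phi_0(1)$.

The zeros of $u_e$ are the points $g_e\in\frac2N\BZ\times\BZ$ modulo $\bp$, each with a unique $k_e$. This lattice is generated by
$\ba,\bb,\bp$, and its sublattice generated by $\ba,\bp$ has index $cM+N=\tilde N$. Every $\ba$-orbit meets the strip once. So the last identity reads
\begin{equation}\label{eq.res}
2^r\sum_{l\in(\BZ/\tilde N)^r}\Psi(l\bb)=\sum_aA_{c,a}(\tau,\delta)\,U_a(\vartheta),\qquad
U_a(\vartheta)=\sum_{k\in(\BZ/N)^r}P'_a(\xi^k)\frac{\Psi(0)}{\Psi(k\ba)} .
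\end{equation}
The $U_a$ are built from the sines \eqref{eq.sines} alone, so they do not depend on $c$. Among $N$ consecutive sines
$\sin\pi(\delta_\nu+s\tau)$ just one vanishes at $\vartheta=0$, and it does so simply. Since $|\ell_\nu(k)|\le2N$ for $0\le k_e<N$, the $U_a$ have
poles at $\vartheta=0$ of order bounded independently of $\tau$.

Finally let $\vartheta\to0$. With the usual convention for products of negative length, and $k_\nu=\kappa_\nu+\ell_\nu(l)$,
$$
\Psi(l\bb)=\Pi(\vartheta)\,\chi(l)\prod_\nu G(\delta_\nu,0)\prod_{s=0}^{k_\nu-1}2\sin\pi(\delta_\nu/j-s\tilde\tau),\qquad
\Pi(\vartheta)=\prod_\nu\prod_{s=0}^{\beta_\nu-1}2\sin\pi(\delta_\nu+s\tau).
$$
Here $\Pi$ is independent of $c$ and has bounded order at $\vartheta=0$. Complete each product over $s<k_\nu$ to
$\lceil k_\nu/\tilde N\rceil$ full periods, and use \eqref{eq.period}. If the $n_\nu$ of a tetrahedron add up to $\tilde N-1$, its
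three products give
$$
2\vartheta\prod_{i=0}^2\frac{\sigma_i^{\lceil k_i/\tilde N\rceil}}{\{n_i\}!}+O(\vartheta^2),
$$
in the notation of \eqref{eq.Z} at $\tilde\tau$. Otherwise they give $O(\vartheta^2)$. By \eqref{eq.G0},
$$
\lim_{\vartheta\to0}\frac{\vartheta^{2r}}{\Pi(\vartheta)}\sum_l\Psi(l\bb)=C(N)\,j^{3r/2}\calZ(\tilde\tau),
$$
with $C(N)\neq0$ independent of $c$. Multiply \eqref{eq.res} by $\vartheta^{2r}/\Pi(\vartheta)$ and take the constant term in $\vartheta$.
The right side becomes a linear combination of the derivatives $\partial_\delta^\lambda A_{c,a}(\tau,0)$ with $|\lambda|\le n_1$. Here $n_1$ is
independent of $\tau$ and $c$, and the coefficients are independent of $c$. Let $A_c(\tau)$ be the vector of these derivatives, and
$U(\tau)$ the vector of coefficients divided by $2^rC(N)$. This proves Proposition \ref{prop.A}. \qed

\section{Slow growth of the coefficients implies algebraicity}\label{sec.arith}

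Let $\phi_N$ be the $N$-th cyclotomic polynomial. Any finite set of Taylor coefficients of $g\in\calH$, at any roots of unity, can be
computed from a polynomial in $\BZ[q]$ congruent to $g$ modulo $(q)_k$, with $k$ large. If $g$ vanishes to order at least $\mu_N$ at $\be(1/N)$ for
finitely many $N$, this polynomial is divisible by $\prod\phi_N^{\mu_N}$. Suppose that $g=b\,(q-1)^m+\cdots$ with $b\ne0$. Two consequences follow.
\begin{itemize}
\item[(H1)] The integer $b$ is divisible by $\prod_{N>1}\phi_N(1)^{\mu_N}$. Here $\phi_N(1)=p$ if $N$ is a power of the prime $p$.
\item[(H2)] The first nonzero Taylor coefficient of $g$ at a root of unity $\zeta\ne1$ is divisible by $(\zeta-1)^m$ in $\BZ[\zeta]$.
\end{itemize}

\begin{lemma}\label{lem.gevrey}
There is $C=C(K)$ such that, for every root of unity $\zeta$ of prime order $p$ and every $\mu\ge0$, the coefficient of
$(q-\zeta)^\mu$ in $f_K$ has modulus at most $(p+\mu)^{C(p+\mu)}$.
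\end{lemma}

\begin{proof}
Let $L=p(\mu+1)$. Only the terms $k<L$ of $f_K$ contribute. By \eqref{eq.cyc} and Lagrange interpolation their sum is
$$
\sum_{n=1}^LJ_n(q)\prod_{j\le L,\ j\ne n}\frac{2-\lambda_j}{\lambda_n-\lambda_j}.
$$
Insert the $R$-matrix state sum for $J_n$; see \cite{GL1}. We get at most $L^C$ terms. Each is $\pm q^{O(L^2)}$ times a bounded
number of factors $(q)_a^{\pm1}$ with $a\le2L$.

Let $|q-\zeta|=\rho=L^{-3}/10$. The monomials are bounded. In $(q)_a$ at most $2(\mu+1)$ factors $1-q^i$ have $p\mid i$, and their
moduli lie between $\rho/2$ and $1$. The other factors equal $(1-\zeta^i)(1+O(1/L))$. The numbers $1-\zeta^i$ have product $p$ over a full period, and
moduli between $1/p$ and $2$. Hence $\log|(q)_a|=O((p+\mu)\log L)$, and Cauchy's estimate gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.3}]
Let $0<\delta\le1$. The assumed bound is preserved, with a different $R$, by the analytic change of variable from $1/x$ to $q-1$. Let $L$ be large and
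$M=L^3$. For $i<L$ and $j<M$ the coefficient of $(q-1)^n$ in $q^jf_K^i$ is an integer of modulus at most $R_1^{n+M}n!^\delta$.
By Siegel's lemma, applied to $M$ equations in $LM$ unknowns, there are integers $c_{ij}$, not all zero, with
$\log\max|c_{ij}|=O(L^2\log L)$, such that
$$
g=\sum_{i<L,\ j<M}c_{ij}\,q^jf_K^i
$$
vanishes to order at least $M$ at $q=1$. We show that $g=0$. Otherwise $g=b\,(q-1)^m+\cdots$ with $b\ne0$ and $m\ge M$, and
\begin{equation}\label{eq.b}
\log|b|\le\delta\,m\log m+O(m).
\end{equation}

For a prime $p\le m^{1/4}$ let $\mu_p$ be the minimum of $m$ and the order of $g$ at $\be(1/p)$. Suppose that $\mu_p<m$. By (H2) the leading
coefficient at this point has norm at least $p^m$ in absolute value. So some conjugate of it has modulus at least $p^{m/(p-1)}$. Estimating that conjugate by Lemma
\ref{lem.gevrey} and the Leibniz rule gives
$$
\frac{m\log p}{p}\le C_2\,(\mu_p+Lp)\log m+O(L^2\log L),
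$$
where $C_2\ge1$ depends only on $K$. The left side is at least $m^{3/4}\log2$, while $Lp$ and $L^2$ are at most $m^{2/3}$. For large $L$ it follows that
$$
\mu_p\ge\frac{m\log p}{2C_2\,p\log m}.
$$
This also holds if $\mu_p=m$. Now use (H1) and $\sum_{p\le x}(\log p)^2/p\sim\frac12(\log x)^2$:
$$
\log|b|\ge\sum_{p\le m^{1/4}}\mu_p\log p\ge\frac{m\log m}{100\,C_2}.
$$
For $\delta<1/(100\,C_2)$ and large $L$ this contradicts \eqref{eq.b}.
\end{proof}

\section{Knots of volume zero, and the proof of Theorem \ref{thm.1}}\label{sec.zero}

\subsection{Knots of volume zero}

The nontrivial knots with $V(K)=0$ are obtained from nontrivial torus knots by cabling and connected sum \cite{Bu}.

\begin{proposition}\label{prop.zero}
If $K$ is nontrivial and $V(K)=0$, there are no $R$ and $\delta<1$ with $|a_{K,n}|\le R^{n+1}n!^\delta$ for all $n$.
\end{proposition}

\begin{proof}
Put $q=e^h$. By \eqref{eq.cyc} there is a unique $g_K(u)\in\BQ[[u,h]]$ with $g_K(nh)=\sinh(nh/2)J_n(e^h)$ for all $n\ge1$. It is odd in $u$, and
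$$
f_K(e^h)=2g_K'(0),\qquad g_{K_1\#K_2}=g_{K_1}g_{K_2}/\sinh(u/2).
$$
Let $K'$ be the $(p,s)$-cable of $K$, with $p\ge2$ strands. The cabling formula \cite{Mo,Ve} reads, up to the sign convention for $s$,
$$
g_{K'}(nh)=e^{\gamma h}e^{psn^2h/4}\sum_{k=-(n-1)/2}^{(n-1)/2}e^{-s(2pk+1)^2h/4p}\,g_K\big((2pk+1)h\big).
$$
Here and below $\gamma$ denotes a real constant. Let $\nabla=h\partial_u-su/2p$ and $\mu(v)=\sinh v/\sinh pv$. We have
$(e^{a\nabla}\varphi)(0)=e^{-sa^2h/4p}\varphi(ah)$ and $\sinh(pnv)\mu(v)=\sinh v\sum_ke^{2pkv}$. An even function of $\nabla$, applied to $g_K$,
vanishes at $u=0$. So the sum above equals $(e^{pn\nabla}\mu(\nabla)g_K)(0)$, and therefore
\begin{equation}\label{eq.cable}
g_{K'}(u/p)=e^{\gamma h}\mu(\nabla)g_K(u)=e^{\gamma h}\,e^{-(p/s)h\partial_u^2}\,\mu(su/2p)\,e^{(p/s)h\partial_u^2}g_K(u).
\end{equation}

Call a function of $u$ {\em basic} if it is holomorphic near $0$ and off the imaginary axis, and decays exponentially in every closed sector
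which avoids that axis. Consider the series obtained by expanding in $u$ and $h$ an expression
\begin{equation}\label{eq.class}
e^{\gamma h}\int_{[0,1]^e}\int_{\BR^d}P(k,t)\prod_{a=1}^d\hat\varphi_a(k_a)\,e^{iuL_t(k)+hQ_t(k)}\,dk\,dt .
\end{equation}
Here $P$ is a polynomial, the $\hat\varphi_a$ are Fourier transforms of basic functions, and $L_t$ and $Q_t$ are real linear and quadratic forms depending
polynomially on $t$. This class of series contains the basic functions. It is closed under products, real scalings of $u$, and $e^{ah\partial_u^2}$ for real $a$. For odd series it is
also closed under $\varphi\mapsto\varphi/u=\int_0^1\varphi'(tu)\,dt$.

The functions $\mu(su/2p)$ and $u/\sinh(u/2)$ are basic. So is $\sinh(u/2)\mu(su/2p)$ when $p,|s|\ge2$ are coprime. By \eqref{eq.cable}, applied to the unknot, the class contains $g_K$ for every
nontrivial torus knot. By induction it contains $g_K$ for our $K$. Thus
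$$
I(h):=e^{-\gamma h}f_K(e^h)=\sum_{n\ge0}\frac{h^n}{n!}\iint\psi(k,t)\,Q_t(k)^n\,dk\,dt,
\qquad \psi=2iL_tP\prod_a\hat\varphi_a .
$$
The formula $\hat\varphi(\lambda k)=(2\pi\lambda)^{-1}\int\varphi(u/\lambda)e^{-iku}du$ shows that $\psi(\lambda k,t)$ extends holomorphically to
$\mathrm{Re}\,\lambda>0$, and is $O(e^{-c|\lambda k|})$ on closed subsectors. Define
$$
I_\pm(h)=\iint\psi(\lambda k,t)\,e^{\pm iQ_t(k)}\lambda^d\,dk\,dt,\qquad h=\pm i/\lambda^2 .
$$
These functions are holomorphic for $|\arg(\mp ih)|<\pi$, and bounded on closed subsectors. Taylor's formula for $e^{\pm iQ}$ shows that on such subsectors they differ from the first $n$
terms of $I(h)$ by at most $C^{n+1}n!\,|h|^n$. By Watson's theorem \cite{Ba}, the Borel transform of $I(h)$ has at most exponential growth on every nonreal ray, and the $I_\pm$ are the Borel sums of $I(h)$.

Suppose that the coefficients satisfy the bound with $\delta<1$. Then the Borel transform is entire of finite order. By the Phragm\'en-Lindel\"of principle it has exponential type, so
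$I(h)$ converges. Both $I_+$ and $I_-$ continue its sum, and they glue to a bounded entire function. Hence $f_K(e^h)=e^{\gamma h}$.

On the other hand $f_K(e^h)=1+c_2(K)h^2+O(h^3)$, where $c_2$ is the second coefficient of the Conway polynomial. So $\gamma=0$ and $c_2(K)=0$. But $c_2$ is additive under connected sum, and
$c_2(K')=p^2c_2(K)+(p^2-1)(s^2-1)/24$ for a cable. So $c_2(K)>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm.1}}

Clearly (a) implies (b) and (d), and (b) implies (c).

Suppose that (c) holds for a nontrivial knot $K$. By Proposition \ref{prop.zero}, $V(K)>0$. By Theorem \ref{thm.3}, $P(q,f_K)=0$ for some $P\ne0$. For fixed $k$, the points
$\be(n/(kn+1))$ tend to $\be(1/k)$, at a distance comparable to $1/n$. So the leading coefficient of $P$ in $y$ has modulus at least $n^{-C}$ at these points, for large $n$. The values of
$f_K$ there are then polynomially bounded in $n$, contrary to Theorem \ref{thm.2}. Thus (c) implies (a).

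Finally let $K$ be nontrivial, and let $K'$ be the connected sum of $K$ and its mirror image. Then $\la K'\ra_N=|\la K\ra_N|^2$. As $K'$ is nontrivial, we have just shown that
$f_{K'}-1$ has a nonzero Taylor series at $q=1$. By (H1) it vanishes at $\be(1/N)$ for only finitely many prime powers $N$. Thus (d) implies (a). \qed

\appendix

\section{An estimate for the double sine function}

We use the following standard facts; see \cite{Ru,KLS}. Let $\Omega=1+j$. For $0<\mathrm{Re}\,z<\Omega$,
\begin{equation}\label{eq.Sint}
\log S(z)=\int_0^\infty\Big(\frac{\sinh((\Omega-2z)t)}{2\sinh(jt)\sinh t}-\frac{\Omega-2z}{2jt}\Big)\frac{dt}t .
\end{equation}
The function $S$ is meromorphic in $z\in\BC$ and $j\in\BC\setminus(-\infty,0]$. Its poles are at $-a-bj$ and its zeros at $\Omega+a+bj$, for integers $a,b\ge0$. It satisfies
\begin{equation}\label{eq.S}
S(z+j)=2\sin(\pi z)S(z),\quad S(z+1)=2\sin(\pi z/j)S(z),\quad S(z)S(\Omega-z)=1,\quad\lim_{z\to0}zS(z)=\frac{\sqrt j}{2\pi}.
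\end{equation}
As $z\to\infty$ in a small sector around $\pm i\BR_{>0}$, and locally uniformly for $j$ near the positive axis,
\begin{equation}\label{eq.Sasy}
\log S(z)=\mp\frac{\pi i}{2j}\Big(z-\frac\Omega2\Big)^2+O(1).
\end{equation}

\begin{lemma}\label{lem.bound}
Fix $c\ge1$, $B\ge9$, and $\alpha_0,\alpha_1,\alpha_2\ge0$ with sum $\pi$. Let $0<3Bj\le1$. Suppose that $g_0,g_1,g_2\in\BC\times\BZ$ have $z$-coordinates
$\alpha_a/(\pi c)+\beta'_a\eta+iy_a$, where $\beta'_a$ and $y_a$ are real, $|\beta'_a-B(1-3\alpha_a/\pi)|\le8$ and $|y_0+y_1+y_2|\le3\eta$. Then
$$
\sum_a\log|G(g_a)|\le-\frac{\sum_a\Lambda(\alpha_a)}{\pi c^2\eta}-\pi\Big(\frac B2-8\Big)\sum_a|y_a|+C\log\frac1\eta .
$$
\end{lemma}

\begin{proof}
Let $0<x<\Omega$ and $\rho=\min(x,\Omega-x)$. Differentiating \eqref{eq.Sint} gives
$$
j\,\partial_x\log|S(x+iy)|=\int_0^\infty\frac{1-k(t)\cos2yt}{t^2}\,dt,\qquad
k(t)=\frac{jt^2\cosh((\Omega-2x)t)}{\sinh(jt)\sinh t}.
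$$
Here $k(t)=1+O(t^2)$ for $t\le1$, and $k(t)=O(t(1+jt)e^{-2\rho t})$ for $t\ge1$. So, uniformly in $y$,
\begin{equation}\label{eq.der}
j\,\partial_x\log|S(x+iy)|=\pi|y|+O\big(\log(2/\rho)+j/\rho\big).
\end{equation}
Extend $\Lambda$ holomorphically to the strip $0<\mathrm{Re}\,\theta<\pi$, and continuously to its closure. For $0\le\mathrm{Re}\,z\le1$, the mean of $\log S$ over $[z,z+j]$ is $-\Lambda(\pi z)/(\pi j)$.
Indeed, by \eqref{eq.S} both have the same derivative, and both vanish at $z=1/2$.

Drop the index $a$ for a moment. The factors of $G(g)$ have arguments $z+s\eta+s'/c$, whose real parts lie in $[\eta,\Omega-\eta]$. Use \eqref{eq.der} to compare each with the mean over the segment of
length $j$ which starts at $\alpha/(\pi c)+s'/c+iy$. The argument is displaced from the midpoint of this segment by $(\beta'+s)\eta-j/2$. Sum over the factors, and use
$\sum_{s'}\Lambda(\theta+\pi s'/c)=\Lambda(c\theta)/c$. This gives
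\begin{equation}\label{eq.logG}
\log|G(g)|=-\frac{\Lambda(\alpha)+E_\alpha(\pi cy)}{\pi c^2\eta}+\pi\Big(\beta'-\frac12\Big)|y|+O\Big(\log\frac1\eta\Big),
\end{equation}
where
$$
E_\alpha(y)=\mathrm{Re}\,\Lambda(\alpha+iy)-\Lambda(\alpha)=\int_0^{|y|}\arctan(\cot\alpha\,\tanh s)\,ds
=\Big(\frac\pi2-\alpha\Big)|y|+O(1).
$$

We claim that $\sum_aE_{\alpha_a}(y_a)\ge0$ when $\sum y_a=0$. This is clear if no angle is obtuse. If $\alpha_2>\pi/2$, then $E_{\alpha_2}=-E_{\alpha_0+\alpha_1}$. For $\alpha<\pi/2$ the function $E_\alpha$ is
convex, with Legendre transform
$$
E^*_\alpha(\theta)=\int_0^{|\theta|}\mathrm{artanh}(\tan\alpha\,\tan s)\,ds,\qquad|\theta|<\pi/2-\alpha .
$$
The addition formulas for $\tan$ and $\tanh$ give $E^*_{\alpha_0}+E^*_{\alpha_1}\le E^*_{\alpha_0+\alpha_1}$. Hence
$E_{\alpha_0+\alpha_1}(y_0+y_1)\le E_{\alpha_0}(y_0)+E_{\alpha_1}(y_1)$, which is the claim.

Since the $E_\alpha$ are Lipschitz, the sum $E=\sum_aE_{\alpha_a}(\pi cy_a)$ satisfies both
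$$
E\ge-C\eta\qquad\text{and}\qquad E\ge\pi c\sum_a\Big(\frac\pi2-\alpha_a\Big)|y_a|-C .
$$
Averaging these with weights $1-3Bj$ and $3Bj$ gives $E/(\pi c^2\eta)\ge3B\sum_a(\pi/2-\alpha_a)|y_a|-C'$. After substitution in \eqref{eq.logG}, the coefficient of $|y_a|$ is at most
$\pi\beta'_a-3B(\pi/2-\alpha_a)\le-\pi(B/2-8)$.
\end{proof}

\end{document}
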